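\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Tate}{\operatorname{Tate}}
\newcommand{\Perfd}{\operatorname{Perfd}}

\title{The Tate central extension of $p$-adic loop groups\\ via $K$-theory and v-descent}
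\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct the Tate central extension for the loop groups of $p$-adic geometry, in which Laurent series are replaced by the de Rham period ring of a perfectoid ring. It comes from a delooping theorem for the sheaf of $K$-theory spaces on the v-site, which also gives a determinant line bundle on the $B_{\mathrm{dR}}^+$-affine Grassmannian and on its degeneration to the Witt vector affine Grassmannian. For a split, simple, simply connected group we compute the Picard group of the Grassmannian, and we prove that the extension of level one is universal among central extensions with separated kernel. We also prove a Borel--Weil theorem in characteristic zero. It shows that there the determinant bundle has no non-zero global section and is not locally trivial in the analytic topology.
\end{abstract}

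\section{Introduction}
\subsection*{Background and aim}
The quotient of two nested lattices in $R((t))^n$ is a finite projective $R$-module. Its determinant gives the determinant line bundle on the affine Grassmannian and the Tate central extension of the loop group. Following an idea of Beilinson and Drinfeld (\cite{drinfeld}, 5.5), Saito \cite{saito2} refined the determinant to a torsor over the sheaf of $K$-theory spaces, by showing that the $K$-theory of Tate vector bundles is the classifying space of this sheaf. Braunling, Groechenig and Wolfson \cite{bgw} compared his torsor with the classical constructions; for later developments see \cite{heleodoro} and \cite{osipov}. For a simple, simply connected group, the classical theory has three main conclusions: the Picard group of the Grassmannian is $\ZZ$, the extension of level one is universal in a suitable sense, and the sections of the ample generator realize the basic representation. See \cite{faltings} and \cite{garland}.

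In $p$-adic geometry (\cite{sw}, \cite{fs}) the ring $R$ is perfectoid, and $R[[t]]$ is replaced by a ring $\BB^+$ with $\BB^+/\xi=R$. It is $W(R)$ in characteristic $p$ and $B^+_{\mathrm{dR}}(R)$ in characteristic zero. This ring has no natural $R$-algebra structure. A quotient of lattices is therefore not an $R$-module, and the classical construction does not apply. In characteristic $p$ a determinant line bundle was conjectured by Zhu \cite{zhu} and constructed, together with a central extension, by Bhatt and Scholze \cite{bs}. Their $K$-theoretic construction uses de Jong's alterations to reduce to regular schemes over $\mathbb{F}_p$. We know of no earlier construction in characteristic zero.

The aim of this article is to construct the Tate central extension over all perfectoid rings and to determine which of the three conclusions remain true. The first two do, and the universal property holds for arbitrary separated kernels. The third fails in characteristic zero, where the sections over each Schubert variety form a single irreducible representation of the finite-dimensional group.

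\subsection*{Summary of the results}
Let $\Perfd$ be the site of affinoid perfectoid spaces $S=\Spa(R,R^+)$ over $\ZZ_p$, of arbitrary characteristic, with the v-topology. Its final sheaf is $\Spd\ZZ_p$. Put $\cO(S)=R$ and $\Gm(S)=R^\times$. By a line bundle we always mean an $\cO$-module that is v-locally free of rank one.

Let $\xi$ generate the kernel of Fontaine's map $W(R^{\flat+})\to R^+$, and let $\varpi^\flat\in R^{\flat+}$ be a pseudo-uniformizer. We write $\BB^+(S)$ for the $\xi$-adic completion of $W(R^{\flat+})[1/[\varpi^\flat]]$, and put $\BB(S)=\BB^+(S)[1/\xi]$. The element $\xi$ is a non-zero-divisor and $\BB^+(S)/\xi=R$. For an affine group scheme $G$ over $\ZZ_p$ put
$$L^+G(S)=G(\BB^+(S)),\qquad LG(S)=G(\BB(S)),\qquad \Gr_G=LG/L^+G.$$
For reductive $G$, the generic fiber of $\Gr_G$ is the $B_{\mathrm{dR}}^+$-affine Grassmannian and the special fiber is the v-sheaf attached to the Witt vector affine Grassmannian.

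Let $\cH(S)$ be the exact category of finitely presented $\BB^+(S)$-modules that are killed by a power of $\xi$ and have projective dimension at most one. It contains the category $\mathcal{P}(R)$ of finite projective $R$-modules. We write $\KK$ for non-connective $K$-theory, $(-)^\natural$ for idempotent completion, and $\displaystyle\lim_{\longleftrightarrow}$ for Beilinson's category of ind-pro-objects, as in \cite{saito2}.

\begin{df}
We call $\Tate(S)=(\displaystyle\lim_{\longleftrightarrow}\cH(S))^\natural$ the category of {\rm $p$-adic Tate objects} over $S$. We denote by $\cK$ and $\cK_{\Tate}$ the hypercomplete v-sheaves of spaces associated with
$$S\mapsto\Omega^\infty\KK(R)\qquad\text{and}\qquad S\mapsto\Omega^\infty\KK(\Tate(S)).$$
\end{df}

\begin{thm}\label{delooping}
The inclusion $\mathcal{P}(R)\subset\cH(S)$ induces an equivalence $B\cK\simeq\cK_{\Tate}$.
\end{thm}

Let $\Pic^{\ZZ}$ be the Picard stack of graded line bundles.

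\begin{cor}\label{det}
\begin{enumerate}
\item Every finite projective $\BB(S)$-module $M$ defines a $\cK$-torsor over $S$ with an action of the sheaf $\operatorname{Aut}M$.
\item The graded determinant $K(R)\to\Pic^{\ZZ}(R)$ extends uniquely to a map of connective spectra $\det:K(\cH(S))\to\Pic^{\ZZ}(R)$ natural in $S$.
\item There is an $L^+\mathrm{GL}_n$-equivariant line bundle $\cL_{\det}$ on $\Gr_{\mathrm{GL}_n}$ whose value at a lattice $\Lambda\subset\Lambda_0=(\BB^+)^n$ is $\det(\Lambda_0/\Lambda)$. In characteristic $p$ it is the bundle of \cite{bs}.
\end{enumerate}
\end{cor}

From now on $G$ is a split, simple, simply connected group over $\ZZ_p$, and $\Gr=\Gr_G$. The one-dimensional Iwahori Schubert variety in $\Gr$ is a projective line. The \textit{level} of a line bundle on $\Gr_S$ is its degree on this line, regarded as a function on $S$.

\begin{thm}\label{picard}
For every v-sheaf $S$, the level identifies $\Pic(\Gr_S)/\Pic(S)$ with the group of locally constant functions $S\to\ZZ[1/p]$ that take integer values at the points of characteristic zero. In particular there is a unique line bundle $\cL$ of level one on $\Gr$ trivialized at the base point.
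\end{thm}

\begin{df}
The {\rm Tate central extension of level one}
$$1\to\Gm\to\widetilde{LG}\to LG\to1$$
is the sheaf of pairs consisting of an element $g$ of $LG$ and an automorphism of $\cL$ covering the action of $g$ on $\Gr$.
\end{df}

Exactness of this sequence is shown along with Theorem \ref{picard}. A group v-sheaf is \textit{separated} if its unit section is a closed immersion. Rigid analytic groups, discrete groups, profinite groups and Banach--Colmez spaces are examples. The following is our main theorem.

\begin{thm}\label{universal}
Let $S$ be a v-sheaf and $A$ a separated commutative group v-sheaf over $S$. Pushout of $\widetilde{LG}$ is an equivalence from the set $\operatorname{Hom}_S(\Gm,A)$ to the groupoid of central extensions of $LG_S$ by $A$.
\end{thm}

Let $\theta$ be the highest root, and let $\iota$ be the Weyl-equivariant linear map from coweights to weights with $\iota(\theta^\vee)=\theta$. For a dominant coweight $\mu$, write $\Gr_\mu$ for the $L^+G$-orbit of $\xi^\mu$ and $\Gr_{\le\mu}$ for its closure.

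\begin{thm}\label{borelweil}
Let $C$ be a complete algebraically closed extension of $\QQ_p$.
\begin{enumerate}
\item For $k>0$, the space $H^0(\Gr_{\le\mu,C},\cL^k)$ is the irreducible representation of $G_C$ of highest weight $k\iota(\mu)$. All its elements vanish outside $\Gr_\mu$.
\item For $k\neq0$ we have $H^0(\Gr_C,\cL^k)=0$, and $\cL^k$ is not trivial on any open neighborhood of the base point, even in $\Gr_{\le\theta^\vee,C}$.
\end{enumerate}
\end{thm}

\begin{remark}
\begin{enumerate}
\item By Theorem \ref{borelweil}, the v-topology is needed in the statement of Theorem \ref{picard} and not only in its proof. The same bundle is ample on the special fiber, by \cite{bs}.
\item Corollary \ref{det} has no analogue for an arbitrary Cartier divisor. Consider $(p)\subset\ZZ_p[\epsilon]$ with $\epsilon^2=0$. The symbol $\{1+\epsilon,p\}$ vanishes in $K_2(\QQ[\epsilon])$ by \cite{vdk}. Its boundary is, up to sign, the class of the automorphism $1+\epsilon$ of the module $\mathbb{F}_p[\epsilon]$. So the determinant over $\mathbb{F}_p[\epsilon]$ does not extend to $p$-power torsion modules.
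\item The idea of obtaining a determinant from d\'evissage and v-descent is due to \cite{bs}; we use products of valuation rings in place of alterations. Computing Picard groups along Demazure resolutions is classical \cite{faltings}, and it was done for Witt vector flag varieties in \cite{aglr}. Our new tool for it is the descent Lemma \ref{descent}. The proof of Theorem \ref{universal} follows Moore's method \cite{moore} of classifying continuous Steinberg symbols, and the new input is Lemma \ref{symbols}.
\end{enumerate}
\end{remark}

\subsection*{Organization and conventions}
Section 2 states the known results that we use, and section 3 contains the proofs. We fix a cut-off cardinal as in \cite{ecd}, section 4. A \textit{geometric point} is $x=\Spa(C,\cO_C)$ with $C$ complete and algebraically closed. Then $\BB^+(x)$ is a complete discrete valuation ring with residue field $C$. Reduction modulo $\xi$ is written $u\mapsto\bar u$. A scheme such as $\PP^1$ is regarded as the v-sheaf $\Spa(R,R^+)\mapsto\PP^1(R)$.

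\section{Recollection on v-sheaves, loop groups and $K$-theory}
A \textit{product of points} is an affinoid perfectoid space with $R^+=\prod_iC_i^+$ and $R=R^+[1/\varpi]$. Here the $C_i^+$ are open bounded valuation rings in complete algebraically closed fields, and $\varpi=(\varpi_i)$ is a family of pseudo-uniformizers with $\varpi_i^p\mid p$.

\begin{thm}\label{vfacts}
\begin{enumerate}
\item The presheaves $\cO$, $\cO^+$, $\BB^+$ and $\BB$ are v-sheaves, and finite projective $R$-modules satisfy v-descent. For $S\in\Perfd$ and $i>0$ the module $H^i_v(S,\cO^+)$ is almost zero. {\rm(\cite{ecd}, 8.7, 8.8; \cite{sw}, 17.1.8; \cite{fs}, VI.1.)}
\item Every $S\in\Perfd$ has a v-cover by a product of points. A product of points is strictly totally disconnected. Its components are indexed by the ultrafilters on the index set, and each has the form $\Spa(C,C^+)$ with $C$ algebraically closed. {\rm(\cite{gleason}, section 1.)}
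\item A separated spatial diamond has a quasi-pro-\'etale cover by a strictly totally disconnected space. All terms of the \v{C}ech nerve are then strictly totally disconnected, and in particular affinoid. {\rm(\cite{ecd}, 11.24, 7.19.)}
\end{enumerate}
\end{thm}

If $a$ is a section of a separated group v-sheaf over a perfectoid space, the locus $a=1$ is given by a closed subset stable under generalization. In particular, equality of two sections can be tested on geometric points.

\begin{thm}\label{pone}
Let $C$ be complete and algebraically closed.
\begin{enumerate}
\item If $C$ has characteristic zero, the sections of $\cO$ on the v-sheaf of a smooth rigid space over $C$ are the rigid analytic functions. {\rm(\cite{scholze}, 6.19.)}
\item Over $\Spa(C,C^+)$, the complex $R\Gamma_v(\PP^1,\cO^+)$ is almost isomorphic to $C^+\oplus C^+[-2]$ in characteristic zero {\rm(\cite{scholze}, 5.1)}, and to $C^+$ in characteristic $p$ (use the two standard charts of the perfected line).
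\item The group $\Pic(\PP^1_C)$ consists of the $\cO(d)$. It is $\ZZ$ in characteristic zero {\rm(\cite{heuer})} and $\ZZ[1/p]$ in characteristic $p$ {\rm(\cite{dh})}.
\end{enumerate}
\end{thm}

Fix a maximal torus $T$ of $G$, opposite Borel subgroups $TU^\pm$, and root homomorphisms $x_\alpha$. Let $I\subset L^+G$ be the preimage of $TU^+$, and put $\Fl=LG/I$. Let $s_0$ be the simple reflection of the affine Weyl group that is not in the finite Weyl group.

\begin{thm}[\cite{fs}, VI.2, VI.5; \cite{sw}, Lecture 19]\label{flags}
Work over $S\in\Perfd$ lying over $\Spd\cO_{\mathbb{C}_p}$.
\begin{enumerate}
\item The sheaf $\Fl$ is the filtered union of closed subsheaves $X_w$, proper over $S$. The geometric points of $X_w$ are those of the cells $IvI/I$ with $v\le w$.
\item For each simple reflection $s$ there is a parahoric subgroup $P_s\supset I$ with $P_s/I\cong\PP^1$, on which $P_s$ acts through $\mathrm{PGL}_2$. The two standard charts are the image of an affine root subgroup and its translate by $s$. If $w=w's>w'$, the second projection maps $X_{w'}\times_{LG/P_s}\Fl$ onto $X_w$.
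\item The sheaf $\Gr$ is the filtered union of the $\Gr_{\le\mu}$, which are proper over $S$. The preimage of $\Gr_{\le\mu}$ in $\Fl$ is one of the $X_w$, and $\Gr_\mu$ is dense in $\Gr_{\le\mu}$.
\end{enumerate}
\end{thm}

We call the fibers of $\Fl\to LG/P_s$ the \textit{$s$-lines}. The line that defines the level is the image of $X_{s_0}$ in $\Gr$. It consists of the base point $e$ and the points $x_{-\theta}(\xi b)\xi^{-\theta^\vee}$ with $b\in\BB^+/\xi$.

Besides Quillen's d\'evissage and resolution theorems \cite{quillen}, we need the following results of $K$-theory.

\begin{thm}\label{kfacts}
\begin{enumerate}
\item For an idempotent complete exact category $\mathcal{A}$ there is a natural equivalence $\KK((\displaystyle\lim_{\longleftrightarrow}\mathcal{A})^\natural)\simeq\Sigma\KK(\mathcal{A})$. {\rm(\cite{saito1}, 1.2.)}
\item An exact functor inducing an equivalence of bounded derived categories induces an equivalence on $\KK$. The group $K_{-1}$ of a small abelian category is zero. {\rm(\cite{schlichting}.)}
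\end{enumerate}
\end{thm}

For a field $F$, let $\mathrm{St}(F)$ be the Steinberg group of the type of $G$, with generators $x_\alpha(b)$. Put
\begin{equation}\label{cocycle}
\begin{gathered}
w_\alpha(u)=x_\alpha(u)x_{-\alpha}(-u^{-1})x_\alpha(u),\qquad h_\alpha(u)=w_\alpha(u)w_\alpha(1)^{-1},\\
c(u,v)=h_\theta(u)h_\theta(v)h_\theta(uv)^{-1}.
\end{gathered}
\end{equation}

\begin{thm}[\cite{steinberg}, \cite{matsumoto}, \cite{suslin}]\label{steinberg}
Let $F=\BB(x)$ for a geometric point $x$. Then $\mathrm{St}(F)$ is the universal central extension of the perfect group $G(F)$, and its kernel is generated by the $c(u,v)$. The function $c$ is a Steinberg symbol: it is bimultiplicative and $c(u,1-u)=1$.
\end{thm}

In types $A_1$ and $C_n$, bimultiplicativity uses Suslin's theorem that the kernel of $K_2\mathrm{Sp}(F)\to K_2(F)$ is the cube of the fundamental ideal of the Witt ring. This cube is zero here, because $F$ is a $C_1$-field by Lang's theorem. Every Steinberg symbol satisfies $c(u,v)=c(v,u)^{-1}$ and $c(u,u)=c(u,-1)$.

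\section{Proofs}
\begin{lemma}\label{devissage}
If $S$ is a product of points, then $K(R)\to K(\cH(S))$ is an equivalence and $K_{-1}(\cH(S))=0$.
\end{lemma}
\begin{proof}
A finitely generated ideal in a product of valuation rings is generated by one element, whose annihilator is generated by an idempotent. Such an ideal is projective, and this property passes to localizations. So $R$ is coherent, and finitely presented $R$-modules have projective dimension at most one.

Write $\BB^+=\BB^+(S)$. Then $R$ is a coherent $\BB^+$-module. Over any ring, coherent modules are stable under kernels, cokernels and extensions. Hence each $\BB^+/\xi^n$ is coherent, and the finitely presented $\BB^+$-modules killed by a power of $\xi$ form an abelian category $\mathcal{A}$. For $M\in\mathcal{A}$, the quotients $\xi^iM/\xi^{i+1}M$ are finitely presented $R$-modules. The resolution and d\'evissage theorems give $K(R)\simeq K(\mathcal{A})$.

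The same filtration shows that $M$ has projective dimension at most two over $\BB^+$. So the kernel of a surjection $(\BB^+/\xi^n)^r\to M$ lies in $\cH(S)$. The subcategory $\cH(S)$ is closed under extensions and under kernels of surjections. Therefore $D^b(\cH(S))\simeq D^b(\mathcal{A})$, and we conclude by Theorem \ref{kfacts}-(2).
\end{proof}

\noindent{\bf Proof of Theorem \ref{delooping} and Corollary \ref{det}.}
Let $S'\to S$ be a map and $M\in\cH(S)$. The module $\operatorname{Tor}_1^{\BB^+(S)}(M,\BB^+(S'))$ is a $\xi$-power torsion submodule of a projective $\BB^+(S')$-module, so it is zero. Thus base change is an exact functor $\cH(S)\to\cH(S')$, compatible with the inclusion of $\mathcal{P}(R)$. Theorem \ref{kfacts}-(1) gives a natural map
$$BK(R)\longrightarrow\Omega^\infty\Sigma\KK(\cH(S))\simeq\Omega^\infty\KK(\Tate(S)).$$
By Lemma \ref{devissage} it is an equivalence on products of points. These cover every object of $\Perfd$, so the map induces isomorphisms on all homotopy sheaves. This proves Theorem \ref{delooping}.

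A finite free $\BB^+$-module $\Lambda$ gives the Tate object $(\xi^{-j}\Lambda/\xi^{-i}\Lambda)_{i\le j}$, which is functorial for linear maps of $\Lambda[1/\xi]$. Passing to idempotent completions, we get a functor from finite projective $\BB(S)$-modules to $\Tate(S)$. As in \cite{saito2}, this gives a map $B\operatorname{Aut}M\to\cK_{\Tate}\simeq B\cK$ over $S$, which proves (1).

The map $K(R)\to K(\cH(S))$ also induces isomorphisms on homotopy sheaves. The stack $\Pic^{\ZZ}$ is a truncated, hence hypercomplete, v-sheaf by Theorem \ref{vfacts}-(1). This proves (2).

For an arbitrary lattice $\Lambda$ put
$$\cL_{\det}(\Lambda)=\det(\Lambda_0/\xi^N\Lambda_0)\otimes\det(\Lambda/\xi^N\Lambda_0)^{-1},\qquad N\gg0,$$
and forget the grading. Multiplicativity of $\det$ in exact sequences makes this independent of $N$, and it is functorial in the pair $(\Lambda_0,\Lambda)$. The determinant of \cite{bs} is a natural extension of the usual one in characteristic $p$, so it agrees with ours by the uniqueness in (2), applied over $\Spd\mathbb{F}_p$. This proves (3).

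\medskip
We now turn to the Picard group.

\begin{lemma}\label{descent}
Let $\pi:Y\to X$ be a map of v-sheaves which, v-locally on $X$, is a closed subsheaf of $\PP^1_X$. Suppose that its fiber over each $\Spa(C,C^+)$, with $C$ algebraically closed, is either a section or the whole line.
\begin{enumerate}
\item We have $\pi_*\cO=\cO$. In particular $\pi^*$ is fully faithful on line bundles.
\item A line bundle on $Y$ comes from $X$ if and only if it has degree zero on each geometric fiber that is a line.
\item If $\pi$ is a $\PP^1$-bundle, the fiber degree of a line bundle is locally constant on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The assertions are v-local; for (2) this follows from (1). So let $X=\Spa(R,R^+)$ be strictly totally disconnected, with pseudo-uniformizer $\varpi$, and let $Y\subset\PP^1_X$. Take a \v{C}ech nerve $Y_\bullet\to Y$ as in Theorem \ref{vfacts}-(3). Put $A^n=\cO(Y_n)$ and $A^{n,+}=\cO^+(Y_n)$, and write $\delta$ for the differential.

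Subscripts will denote base change to a component $x=\Spa(C,C^+)$ of $X$, or to a clopen neighborhood $V$ of it. The ring $A_x^{n,+}$ is the $\varpi$-adic completion of $\varinjlim_VA_V^{n,+}$. The complex $A_x^{\bullet,+}$ almost computes $R\Gamma_v(Y_x,\cO^+)$. By Theorem \ref{pone}-(2), the augmented complex
$$C^+/\varpi^3\to A_x^{0,+}/\varpi^3\to A_x^{1,+}/\varpi^3\to A_x^{2,+}/\varpi^3$$
has cohomology killed by $\varpi$ at its two middle terms. An equation that holds over $x$ modulo $\varpi^3$ holds over some $V$, and $X$ is a finite disjoint union of such neighborhoods. We obtain the following.
\begin{enumerate}
\item[(a)] If $a\in A^{0,+}$ and $\delta a\equiv0\bmod\varpi^3$, then $\varpi a\in R^++\varpi^3A^{0,+}$.
\item[(b)] If $a\in A^{1,+}$ and $\delta a\equiv0\bmod\varpi^3$, then $\varpi a\in\delta A^{0,+}+\varpi^3A^{1,+}$.
\end{enumerate}
If $a\in A^{0,+}$ and $\delta a=0$, then (a) gives $a=r/\varpi+\varpi^2a_1$ with $r\in R^+$, $a_1\in A^{0,+}$ and $\delta a_1=0$. Iterating, we find $a\in R$. The map $R\to A^0$ is injective because $\pi$ is surjective. This proves (1).

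A line bundle on $Y$ is trivial on $Y_0$, so it is given by a cocycle $g\in(A^1)^\times$. Suppose that it is trivial over the rank one point of $x$. Replacing $C^+$ by $\cO_C$ does not change the rings $A_x^n$, so $g$ is the coboundary of a unit of $A_x^0$. Approximate this unit and its inverse over a neighborhood $V$. After shrinking $V$ and changing $g$ by a coboundary, we have $g\in1+\varpi^4A_V^{1,+}$.

Suppose $g=1+\varpi^na$ with $n\ge4$ and $a\in A_V^{1,+}$. The cocycle condition gives $\delta a\equiv0\bmod\varpi^3$. By (b) there is $b\in A_V^{0,+}$ with $\varpi a\equiv\delta b\bmod\varpi^3$. Dividing $g$ by the coboundary of $1+\varpi^{n-1}b$ gives a cocycle in $1+\varpi^{n+2}A_V^{1,+}$, since $2n-2\ge n+2$. The product of the successive corrections converges, so the bundle is trivial over $V$.

By Theorem \ref{pone}-(3), degree zero implies triviality on a fiber. This proves (2). If a bundle $M$ has degree $a/p^j$ over $x$, apply the same argument to $M^{p^j}\otimes\cO(-a)$. This proves (3).
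\end{proof}

Work over $S$ as in Theorem \ref{flags}. For $w=w's>w'$, put $D=X_{w'}\times_{LG/P_s}\Fl$ and consider the projections
$$X_{w'}\xleftarrow{\ r\ }D\xrightarrow{\ q\ }X_w.$$
The map $r$ is a $\PP^1$-bundle with the diagonal section $\sigma$. The map $q$ is a closed subsheaf of a $\PP^1$-bundle, and its fiber over $y$ is the intersection of $X_{w'}$ with the $s$-line through $y$. An $s$-line has one point in a cell $IvI/I$ with $vs>v$, and all its other points lie in the cell of $vs$. So this non-empty intersection is a point or the whole line. Thus Lemma \ref{descent} applies to both $r$ and $q$.

The group $I$ acts on $P_s/I$ by projective transformations fixing the base point. Hence there is a line bundle $\cO(\sigma)$ on $D$, of degree one along $r$, with a section vanishing exactly on $\sigma$. We have $\sigma^*\cO(\sigma)=\cT_s$, where $\cT_s$ is the line bundle on $\Fl$ attached to the character of $I$ on the tangent line of $P_s/I$ at the base point. If a line bundle $M$ on $X_w$ has degree $d\in\ZZ$ on the fibers of $r$, Lemma \ref{descent} gives
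\begin{equation}\label{step}
q^*M\cong r^*(M\otimes\cT_s^{-d})\otimes\cO(\sigma)^d.
\end{equation}

\begin{lemma}\label{schubert}
\begin{enumerate}
\item We have $\cO(X_w)=\cO(S)$.
\item A line bundle on $X_w$ which has degree zero on all $s$-lines contained in $X_w$, for all $s$, comes from $S$.
\item The degree of a line bundle $M$ on the $s$-lines of $\Fl$ is a locally constant function $d_s(M)$ on $S$.
\item Suppose that $M$ is trivial at the base point, and that the $d_s(M)$ are constant integers divisible by $m\ge1$. Then $M$ has an $m$-th root that is trivial at the base point.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows by induction on the length of $w$ from $q_*\cO=\cO$ and $r_*\cO=\cO$. Part (2) follows by induction from (\ref{step}) with $d=0$ and the full faithfulness of $q^*$. For (3), the degree on the $s$-line through $y$ is a locally constant function of $y\in X_w$. By (1), all idempotent functions on $X_w$ come from $S$.

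For (4), suppose that we have a root of $M$ on $X_{w'}$. Then (\ref{step}) gives an $m$-th root of $q^*M$. It has degree zero on the fibers of $q$, so it descends to a root of $M$ on $X_w$. It remains trivial at the base point. By (1) and (2), a root trivialized at the base point is unique up to unique isomorphism. So the roots on the various $X_w$ glue.
\end{proof}

\noindent{\bf Proof of Theorem \ref{picard}.}
The map $\Fl\to\Gr$ is v-locally trivial. Its fiber is $X_{w_0}$, for the longest element $w_0$ of the finite Weyl group. By Lemma \ref{schubert}, line bundles on $\Gr_S$ are therefore the same as line bundles on $\Fl_S$ with $d_s=0$ for $s\ne s_0$. The level is $d_{s_0}$. A line bundle trivialized at $e$ has no non-trivial automorphisms and is determined by its level. In particular the theorem is v-local on $S$. The level is an integer in characteristic zero by Theorem \ref{pone}-(3).

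Let $\cL_{\mathrm{ad}}$ be the pullback of $\cL_{\det}$ under the adjoint representation. A unit $u$ of $\BB^+$ acts on $\det(\BB^+/\xi^n)$ by $\bar u^n$, as one sees from the $\xi$-adic filtration. So $L^+T$ acts on the fiber of $\cL_{\mathrm{ad}}$ at $\xi^\mu$ through the character
$$\sum_\alpha\langle\alpha,\mu\rangle\alpha=2h^\vee\iota(\mu)$$
of $T$. Here the sum is over all roots, and $h^\vee$ is the dual Coxeter number.

For an equivariant line bundle on $\PP^1$, the difference of the weights at the two fixed points is the degree times the tangent weight at the first point. On our line the fixed points are $\xi^{-\theta^\vee}$ and $e$. The weights there are $-2h^\vee\theta$ and $0$, and the tangent weight at $\xi^{-\theta^\vee}$ is $-\theta$. So $\cL_{\mathrm{ad}}$ has level $2h^\vee$, and Lemma \ref{schubert}-(4) gives a root $\cL$ of level one. All integer levels therefore occur. Where a prescribed level is not an integer, $S$ has characteristic $p$. There $\Gm$ is uniquely $p$-divisible, so the required power of $\cL$ exists. This proves the theorem.

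For $g\in LG(S)$, the bundle $g^*\cL$ has level one by Lemma \ref{schubert}-(3). So it is v-locally on $S$ isomorphic to $\cL$, and $\widetilde{LG}$ is a central extension of $LG$ by $\Gm$. It splits over $L^+G$: take the lifts that act trivially on the fiber at $e$. For this action,
\begin{equation}\label{weight}
L^+T\ \text{acts on the fiber of }\cL\text{ at }\xi^\mu\text{ through }\iota(\mu).
\end{equation}
Indeed, the two characters have the same $2h^\vee$-th power, and at a geometric point $\BB^+(x)^\times$ is divisible by every prime other than the characteristic of $C$.

\medskip
The main step toward Theorem \ref{universal} is the following.

\begin{lemma}\label{symbols}
Let $A$ be a separated commutative group v-sheaf over $S$, and let $c:L^+\Gm\times L^+\Gm\to A$ be a map over $S$. Suppose that at each geometric point $x$ it is the restriction of a Steinberg symbol on $\BB(x)$. Then $c=1$.
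\end{lemma}
\begin{proof}
Fix $x=\Spa(C,\cO_C)$ and put $O=\BB^+(x)$. Give $O/\xi^n$ the topology in which $W(\cO_{C^\flat})/\xi^n$ is open and $[\varpi^\flat]$-adic, and give $O$ the limit topology. An identity in $A(x)$ can be checked after enlarging $C$, since $A$ is a v-sheaf.

Let $S_\infty\to x$ be the product of countably many copies $x_1,x_2,\ldots$ of $x$, formed with a constant pseudo-uniformizer. Let $x_\infty$ be the rank one point of the component given by a non-principal ultrafilter. The absolute value of a bounded sequence $(z_k)$ at $x_\infty$ is the limit of the $|z_k|$ along the ultrafilter. We use the following principle.
\begin{quote}
$(*)$ A section of $A$ over $S_\infty$ that is trivial at every $x_k$ is trivial at $x_\infty$.
\end{quote}
Indeed, the locus where it is trivial is closed. Its image in $\pi_0(S_\infty)$ is compact and dense, so the locus meets every component. Being stable under generalization, it contains $x_\infty$.

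Sections of $\BB^+/\xi^n$ over $S_\infty$ are bounded sequences in $O/\xi^n$. Thus a convergent sequence $u_k\to u$ in $O^\times$ is a section of $L^+\Gm$ over $S_\infty$, with value $u$ at $x_\infty$. By $(*)$, if $c(u_k,v)$ is independent of $k$, then it equals $c(u,v)$. A sequence $y_k\in C^{\flat\times}$ with $|y_k|^{\pm1}$ bounded also gives a section $([y_k])$, whose value at $x_\infty$ we write $[y_\infty]$.

\smallskip
\textit{Step 1. If $u^{p^k}\to1$, then $c(u,[z])=1$ for all $z\in C^{\flat\times}$.} We have
$$c(u,[z])=c(u^{p^k},[z^{1/p^k}])$$
for all $k$. Both sequences on the right are sections over $S_\infty$, and the first has value $1$ at $x_\infty$. Now apply $(*)$. This covers all $u\in1+\xi O$, and all $u=[y]$ with $|y-1|<1$.

\smallskip
\textit{Step 2. We have $c(u,[z])=1$ for all $u\in O^\times$.} Since $O^\times=[C^{\flat\times}]\cdot(1+\xi O)$, it remains to treat $u=[y]$. Choose $y_k$ with $|y_k-1|<1$ and $|y_k-1|\to1$. By Step 1 and $(*)$, we have $c([y_\infty],[z])=1$. The point $y_\infty$ lies over the Gauss point of the unit disc over $C^\flat$. If $|y|=1$, then so does $yy_\infty$. The condition $c([\,\cdot\,],[z])=1$ depends only on the underlying point, so $c([yy_\infty],[z])=1$. Hence $c([y],[z])=1$ whenever $|y|=1$. This holds over every geometric point, including $x_\infty$.

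By skew-symmetry we may now assume $|z|\neq1$. Choose new elements $y_k$ that are rational powers of $z$, with $|y_k|\to|y|$. Both $y_k$ and $z$ are integer powers of one element $z'$. Moreover $c([z'],[z'])=c([z'],-1)=1$, because $[z']$ is a square. So $c([y_k],[z])=1$, and $(*)$ gives $c([y_\infty],[z])=1$. Since $|y/y_\infty|=1$, we get $c([y],[z])=1$.

\smallskip
\textit{Step 3. Characteristic $p$.} Here $O=W(C)$. Fix $w\in O^\times$ and let $H=\{u:c(u,w)=1\}$. This is a closed subgroup of $O^\times$ containing the Teichm\"uller elements. Write $-w=[b]v$ with $v\equiv1+p[a]\bmod p^2$. For $z\neq0,-1$, the Steinberg relation for $-[z]v=[z/b]w$ and Step 2 give $1+[z]v\in H$. Putting $z=t^p$, we have
$$1+[z]v\equiv[1+z]\bigl(1+p[h(t)]\bigr)\bmod p^2,\qquad h(t)=\frac{P(t)+at^p}{1+t^p},$$
where $P(t)$ is the reduction of the polynomial $(1+t^p-(1+t)^p)/p$.

The rational function $h(t)=-t+\cdots$ is not constant. It takes all but finitely many values in $C$, and these generate $C$ additively. So $H\cap(1+pO)$ surjects onto $(1+pO)/(1+p^2O)$. For $i\ge1$, the $p$-th power map sends $(1+p^iO)/(1+p^{i+1}O)$ onto the next such quotient. (For $p=2$ and $i=1$ it is $b\mapsto b+b^2$.) Thus $H$ is dense, and $H=O^\times$.

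\smallskip
\textit{Step 4. Characteristic zero.} Here $\exp$ identifies the $\QQ$-vector space $\xi O$ with $1+\xi O$. Let $N$ be the closed subgroup of those $v\in O^\times$ with $c(v,1+\xi O)=1$. It contains $-1$ and the Teichm\"uller elements. By Step 2 it suffices to show $N=O^\times$.

We claim that if $v\in N$ and $1-v$ is a unit, then $1-v\in N$. Fix $a\in\xi O$. There are $b_i\in\xi^iO$ such that, for all $s\in\QQ$,
$$1-v\exp(sa)=(1-v)\exp\Bigl(\sum_{i\ge1}s^ib_i\Bigr).$$
Expand the relation $c(1-v\exp(sa),v\exp(sa))=1$, using $c(1-v,v)=1$ and $v\in N$. Unique divisibility gives $c(\exp b,\exp(sa))=c(\exp(sb),\exp a)$ for $b\in\xi O$. We obtain
\begin{equation}\label{linear}
c(1-v,\exp(sa))^{-1}=c\Bigl(\exp\Bigl(\sum_{i\ge1}s^{i+1}b_i\Bigr),\exp a\Bigr).
\end{equation}
Given $n$, choose finitely many $m_j\in\ZZ$ and $s_j\in\QQ$ with $\sum m_js_j=1$ and $\sum m_js_j^i=0$ for $2\le i\le n$. To do so, solve a Vandermonde system, clear denominators, and rescale the $s_j$. The product of the $m_j$-th powers of (\ref{linear}) for $s=s_j$ reads
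$$c(1-v,\exp a)^{-1}=c(u_n,\exp a),\qquad u_n\in1+\xi^nO.$$
The left side is independent of $n$ and $u_n\to1$. So the left side is $1$, which proves the claim.

It follows that a sum or difference of two elements of $N$ lies in $N$ whenever it is a unit. Consider a unit that is a finite sum of elements $\pm[z_i]$. Start the sum with a further term $[z]$, chosen so that all partial sums are units, and subtract $[z]$ at the end. This shows that the unit lies in $N$. In particular $p\in N$. So $N$ contains every unit of $O$ that lies in the subring generated by $1/p$ and the Teichm\"uller elements. This subring is dense in $O$, and hence $N=O^\times$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{universal}.}
Each group $G(\BB(x))$ is perfect and $A$ is separated, so there are no non-trivial homomorphisms $LG_S\to A$. Central extensions therefore have no non-trivial automorphisms. Both sides of the theorem satisfy v-descent, so we may assume that $S$ is affinoid and lies over $\Spd\cO_{\mathbb{C}_p}$. Fix $\xi$, and fix a root of unity $\zeta\in W(\overline{\mathbb{F}}_p)\subset\BB^+(S)$ of order prime to $p$ with $\zeta^2\neq1$.

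Let $E$ be a central extension of $LG_S$ by $A$. Commutators in $LG$ have canonical lifts to $E$. Let $\tilde x_\alpha(b)$ be the lift of
$$x_\alpha(b)=[\alpha^\vee(\zeta),\,x_\alpha(b/(\zeta^2-1))].$$
This is a map of v-sheaves $\BB\to E$. The formulas (\ref{cocycle}), applied to the $\tilde x_\alpha$, define a map $c_E:L\Gm\times L\Gm\to A$. Its formation commutes with Baer sums and pushouts.

Let $x$ be a geometric point and $F=\BB(x)$. The map $E(x)\to G(F)$ is surjective, because $G(F)$ is generated by commutators. Theorem \ref{steinberg} gives a homomorphism $\mathrm{St}(F)\to E(x)$ over $G(F)$. It sends the generator $x_\alpha(b)$ to $\tilde x_\alpha(b)$, since the commutator formula above also holds in $\mathrm{St}(F)$. So $c_E$ is a Steinberg symbol at $x$.

We show that $E$ splits if $c_E=1$. Every section of $LG$ is v-locally a finite product of elements $x_\alpha(b)$. Indeed, Theorem \ref{flags} reduces this to sections of $I\subset L^+G$. These lie locally in a Weyl translate of the big cell $U^-TU^+$, and $T$ is generated by the coroots. Now send a product of elements $x_\alpha(b)$ to the corresponding product of the $\tilde x_\alpha(b)$. Two expressions for the same section give lifts that differ by a section of $A$. This section is trivial at every geometric point by Theorem \ref{steinberg}, so it is trivial. We have defined a splitting.

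By Lemma \ref{symbols}, $c_E$ is trivial on $L^+\Gm\times L^+\Gm$. Work at a geometric point, and let $b$ be a unit of $\BB^+(x)$. The relation $c_E(1+\xi b,-\xi b)=1$ gives $c_E(1+\xi b,\xi)=1$. Such elements $1+\xi b$ generate $1+\xi\BB^+(x)$. So there is a homomorphism of v-sheaves
$$\varphi_E:\Gm\to A,\qquad\varphi_E(\bar u)=c_E(u,\xi).$$
Since $c_E(\xi,\xi)=c_E(-1,\xi)$, the symbol $c_E$ is trivial if $\varphi_E$ is. Hence $E\mapsto\varphi_E$ is an injective homomorphism from the group of isomorphism classes of central extensions to $\operatorname{Hom}_S(\Gm,A)$. It commutes with pushouts.

It remains to show that $\varphi_E$ is the identity for $E=\widetilde{LG}$. Let $u\in L^+\Gm$, and take lifts $\tilde t$ of $\theta^\vee(u)$ and $\tilde g$ of $\theta^\vee(\xi)$. By (\ref{cocycle}), their commutator is
$$c_E(u,\xi)c_E(\xi,u)^{-1}=\varphi_E(\bar u)^2.$$
Choose $\tilde t$ to act trivially on the fiber of $\cL$ at $e$. The lift $\tilde g$ carries this fiber to the fiber at $\xi^{\theta^\vee}$, on which $\tilde t$ acts by $\bar u^2$, by (\ref{weight}). So $\varphi_E(\bar u^2)=\bar u^2$. Squaring is surjective on the v-sheaf $\Gm$, so $\varphi_E$ is the identity. This proves Theorem \ref{universal}.

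\medskip
From here on we work over a complete algebraically closed extension $C$ of $\QQ_p$. The next lemma is a variant of the standard computation with Faltings's extension (\cite{scholze}, section 6).

\begin{lemma}\label{functions}
Let $f$ be a section of $\cO$ on an open subsheaf $V$ of $\BB^+/\xi^2$, and let $b_0\in V(C)$. Then $a\mapsto f(b_0+\xi a)$ is constant on a disc around $0$.
\end{lemma}
\begin{proof}
Let $\epsilon\in C^\flat$ be a compatible system of primitive $p$-power roots of unity, and let $t=\log[\epsilon]$. Then $t$ is a unit multiple of $\xi$, and $[\epsilon]\equiv1+t\bmod\xi^2$. Let $\mathbb{T}=\Spa C\langle z^{\pm1/p^\infty}\rangle$, and let $\mathbb{D}$ be the closed unit disc with coordinate $a$. Consider
$$\Phi_n:\mathbb{T}\times\mathbb{D}\to\BB^+/\xi^2,\qquad\Phi_n(z,a)=b_0+p^n\bigl([z^\flat](1+ta)-1\bigr).$$
Together with the constant map $b_0$, these form a map on the product of $\mathbb{T}\times\mathbb{D}$ with the profinite set $\mathbb{N}\cup\{\infty\}$. By quasi-compactness, $\Phi_n$ lands in $V$ for some $n$.

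Expand $f\circ\Phi_n=\sum_{m\in\ZZ[1/p]}z^mF_m(a)$. The coefficients $F_m$ are sections of $\cO$ on $\mathbb{D}$, so they lie in $C\langle a\rangle$ by Theorem \ref{pone}-(1). The map $\Phi_n$ is invariant under $(z^\flat,a)\mapsto(\epsilon^jz^\flat,a-j)$ for $j\in\ZZ$. If $jm\in\ZZ$, this substitution fixes $z^m$, so $F_m(a-j)=F_m(a)$. Then $F_m-F_m(0)$ has infinitely many zeros in $\mathbb{D}$, and $F_m$ is constant. Setting $z^\flat=1$ proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{borelweil}.}
Let $k\in\ZZ$, and let $\tau$ be a section of $\cL^k$ on $\Gr_{\le\mu}$. Trivialize the fiber at $\xi^\mu$, and define a function on $L^+G$ by
$$f(g)=g^{-1}\tau(g\xi^\mu).$$
It determines $\tau$, because $\Gr_\mu$ is dense.

For large $N$, the kernel of $L^+G\to G_N=G(\BB^+/\xi^N)$ acts trivially on $\Gr_{\le\mu}$. It acts on $\cL$ by scalars, by Lemma \ref{schubert}-(1), and these scalars are $1$, as one sees at $e$. So $f$ is a function on $G_N$.

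Suppose $N\ge2$. Let $g,h$ be points of $L^+G$ over a complete algebraically closed extension of $C$. Apply Lemma \ref{functions} to the function
$$b\mapsto f\bigl(g\,h\,x_\alpha(\xi^{N-2}b)\,h^{-1}\bigr)$$
on $\BB^+/\xi^2$. Its restriction to the line $b=\xi a$ is analytic and constant on a disc, hence constant. The kernel of $G_N\to G_{N-1}$ is the Lie algebra of $G$, which is spanned by the conjugates of root vectors. So $f$ descends to $G_{N-1}$. By induction and Theorem \ref{pone}-(1), $f$ is an analytic function on $G_C$.

The group $L^+(TU^-)$ fixes $\xi^\mu$. It acts on the fiber of $\cL^k$ through the character $k\iota(\mu)$: use (\ref{weight}) and the fact that the root elements are commutators in this group. By GAGA we obtain an equivariant injection
\begin{equation}\label{injection}
H^0(\Gr_{\le\mu},\cL^k)\hookrightarrow\operatorname{Ind}_{TU^-}^{G}k\iota(\mu).
\end{equation}
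By the classical Borel--Weil theorem, the target is irreducible of highest weight $k\iota(\mu)$ if $k>0$. It is zero if $k<0$ and $\mu\ne0$.

For $k>0$ we show that the source is non-zero. Let $X_w$ be the preimage of $\Gr_{\le\mu}$ in $\Fl$. It suffices to find a non-zero section on $X_w$, by Lemma \ref{schubert}-(1) applied to the fibers of $\Fl\to\Gr$.

Write $\alpha_s$ for the simple affine roots. Comparing the weights at the fixed points, as in the proof of Theorem \ref{picard}, gives $d_{s'}(\cT_s)=\langle\alpha_s,\alpha_{s'}^\vee\rangle$. Regard the degrees of a line bundle $M$ as an affine weight $\lambda$, so that $\langle\lambda,\alpha_s^\vee\rangle=d_s(M)$. Then $M\otimes\cT_s^{-d_s(M)}$ has weight $s\lambda$. If $d_s(M)\ge0$, formula (\ref{step}) turns a non-zero section of this bundle on $X_{w'}$ into a non-zero section of $M$ on $X_{w's}$.

Take a reduced expression $w=s_1\cdots s_l$, and let $\lambda$ be the dominant weight of $\cL^k$. The degrees that occur on applying (\ref{step}) repeatedly are
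$$\langle s_{i+1}\cdots s_l\lambda,\alpha_{s_i}^\vee\rangle=\langle\lambda,s_l\cdots s_{i+1}\alpha_{s_i}^\vee\rangle\ge0.$$
Starting from a non-zero section over the base point, we obtain one on $X_w$. Thus (\ref{injection}) is an isomorphism.

For dominant $\nu<\mu$, restriction from $\Gr_{\le\mu}$ to $\Gr_{\le\nu}$ is an equivariant map between non-isomorphic irreducible representations, so it is zero. This proves (1). Every $\nu$ lies below some larger $\mu$, so $H^0(\Gr,\cL^k)=0$ for $k>0$. For $k<0$ the same vanishing follows from (\ref{injection}).

For the last assertion we may assume $k>0$. Let $\tau$ be a section of $\cL^k$ on an open neighborhood $V$ of $e$ in $\Gr_{\le\theta^\vee}$. We show that $\tau(e)=0$. Consider
$$\gamma:\BB^+/\xi^2\to\Gr_{\le\theta^\vee},\qquad\gamma(b)=x_\theta(b)\xi^{\theta^\vee}.$$
The elements of $x_\theta(\xi^2\BB^+)$ act trivially on the fiber at $\xi^{\theta^\vee}$, since they are commutators in the stabilizer. So the action of $x_\theta$ trivializes $\gamma^*\cL^k$, and $\tau$ becomes a function $f$ on $\gamma^{-1}(V)$.

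The map $a\mapsto\gamma(\xi a)$ extends to a projective line whose point at infinity is $e$. This line is a Weyl translate of the one defining the level, so $\cL^k$ restricts to $\cO(k)$ on it. Our trivialization is a nowhere vanishing analytic section on the affine line. It is therefore a constant multiple of the section of $\cO(k)$ that vanishes to order $k$ at infinity.

The set $\gamma^{-1}(V)$ contains all $\xi a$ with $|a|\ge\rho$, for some $\rho$. By Lemma \ref{functions}, the analytic function $f(\xi a)$ is constant on a disc in this connected region, hence on the whole region. So $\tau$ vanishes at $e$, and it cannot trivialize $\cL^k$. This completes the proof of Theorem \ref{borelweil}.

\begin{thebibliography}{99}
\bibitem{aglr} J. Ansch\"utz, I. Gleason, J. Louren\c{c}o and T. Richarz, \textit{On the $p$-adic theory of local models}, arXiv:2201.01234.
\bibitem{bs} B. Bhatt and P. Scholze, \textit{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
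\bibitem{bgw} O. Braunling, M. Groechenig and J. Wolfson, \textit{The index map in algebraic $K$-theory}, arXiv:1410.1466.
\bibitem{dh} G. Dorfsman-Hopkins, \textit{Projective geometry for perfectoid spaces}, M\"unster J. Math. 14 (2021).
\bibitem{drinfeld} V. Drinfeld, \textit{Infinite-dimensional vector bundles in algebraic geometry (an introduction)}, arXiv:math/0309155.
\bibitem{faltings} G. Faltings, \textit{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).
\bibitem{fs} L. Fargues and P. Scholze, \textit{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{garland} H. Garland, \textit{The arithmetic theory of loop groups}, Publ. Math. IH\'ES 52 (1980).
\bibitem{gleason} I. Gleason, \textit{Specialization maps for Scholze's category of diamonds}, arXiv:2012.05483.
\bibitem{heleodoro} A. Heleodoro, \textit{Determinant map for the prestack of Tate objects}, arXiv:1907.00384.
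\bibitem{heuer} B. Heuer, \textit{Line bundles on rigid spaces in the v-topology}, Forum Math. Sigma 10 (2022).
\bibitem{vdk} W. van der Kallen, \textit{Le $K_2$ des nombres duaux}, C. R. Acad. Sci. Paris 273 (1971).
\bibitem{matsumoto} H. Matsumoto, \textit{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. 2 (1969).
\bibitem{moore} C. Moore, \textit{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).
\bibitem{osipov} D. Osipov, \textit{Local analog of the Deligne--Riemann--Roch isomorphism for line bundles in relative dimension 1}, arXiv:2308.06049.
\bibitem{quillen} D. Quillen, \textit{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341 (1973).
\bibitem{saito1} S. Saito, \textit{On Previdi's delooping conjecture for $K$-theory}, Algebra Number Theory 9 (2015).
\bibitem{saito2} S. Saito, \textit{Higher Tate central extensions via $K$-theory and $\infty$-topos theory}, arXiv:1405.0923.
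\bibitem{schlichting} M. Schlichting, \textit{Negative $K$-theory of derived categories}, Math. Z. 253 (2006).
\bibitem{scholze} P. Scholze, \textit{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem{ecd} P. Scholze, \textit{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem{sw} P. Scholze and J. Weinstein, \textit{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207 (2020).
\bibitem{steinberg} R. Steinberg, \textit{Lectures on Chevalley groups}, Yale University (1968).
\bibitem{suslin} A. Suslin, \textit{Torsion in $K_2$ of fields}, $K$-Theory 1 (1987).
\bibitem{zhu} X. Zhu, \textit{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\end{thebibliography}
\end{document}
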